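\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\Lb}{\overline{\Lambda}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\rank}{rank}
\newtheorem{theorem}{Theorem}[section]
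\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[The \v{S}afarevi\v{c}-Tate group is never modest]{The \v{S}afarevi\v{c}-Tate group at supersingular primes is never modest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At an odd supersingular prime $p$, Sprung showed that the \v{S}afarevi\v{c}-Tate group of an elliptic curve over $\Q$ grows in the cyclotomic tower according to one of three formulas, selected by two $\mu$-invariants. We prove that both invariants vanish for every curve when $p=3$. It follows, for all odd $p$, that two of the three formulas never apply and that both signed Selmer groups are cotorsion. We also obtain a growth formula with an explicit leading term over every abelian field when $p=3$, and over every real abelian field when $p=2$.
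\end{abstract}
\maketitle

\section{Introduction}

A growth formula in Iwasawa theory tells us how large a group is only once we know its $\mu$-invariant. For class groups in cyclotomic $\Z_p$-extensions of abelian fields this invariant is zero, as Ferrero \cite{Fe} proved for $p=2,3$ and Ferrero and Washington \cite{FW} proved in general. This paper proves the analogue of Ferrero's theorem for \v{S}afarevi\v{c}-Tate groups at supersingular primes.

Small primes have a special place here. Let $E/\Q$ be an elliptic curve with good supersingular reduction at $p$, so that $p\mid a_p$. By Hasse's bound, $a_p\ne0$ is possible only for $p\le3$. After the work of Kurihara \cite{Ku} and Perrin-Riou \cite{PR}, Kobayashi \cite{Ko} described the growth of $\Sha$ for $a_p=0$ by means of two signed Selmer groups. Sprung \cite{Sp13} did so for every odd supersingular $p$, using the duals $\X^\sharp,\X^\flat$ of the Selmer groups over $\Q(\mu_{p^\infty})$ that he introduced in \cite{Sp12}.

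Let us recall his answer. Write $\Q_n$ for the $n$-th layer of the cyclotomic $\Z_p$-extension $\Q_\infty/\Q$, and put
\[\varphi_n=p^n-p^{n-1},\qquad q_n=\left\lfloor\frac{p^n}{p+1}\right\rfloor.\]
For a character $\eta$ of $\Gal(\Q(\mu_p)/\Q)$ and $*\in\{\sharp,\flat\}$, let $\mu_*^\eta,\lambda_*^\eta$ be the Iwasawa invariants of $(\X^*)^\eta$, with $\mu_*^\eta=\infty$ if this module is not torsion. We omit $\eta$ when it is trivial. Suppose that $\Sha(E/\Q_n)[p^\infty]$ has finite order $p^{e_n}$ for all $n$, and let $r_\infty$ be the rank of $E(\Q_\infty)$. If $a_p=0$ or $\mu_\sharp=\mu_\flat$, then for $n\gg0$ we have\footnote{We follow the numbering of the arXiv version of \cite{Sp13}, and the parity convention of its Main Theorem 3.13.}
\begin{equation}\label{alternating}
e_n-e_{n-1}=\varphi_n\mu_*+q_n+\lambda_*-r_\infty,\qquad *=\begin{cases}\sharp&\text{if $n$ is odd,}\\ \flat&\text{if $n$ is even.}\end{cases}
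\end{equation}
Otherwise one of two further formulas holds, in which only the module with the smaller $\mu$-invariant appears. Sprung calls this behavior \emph{modesty}. His theorem leaves open which case occurs, how large the leading term is, and whether both $\mu$-invariants are finite.

Our results assume nothing about the rank, the $L$-value or the Galois image of $E$. The first does not assume that $\Sha$ is finite either.

\begin{maintheorem}\label{main}
Let $E/\Q$ have good supersingular reduction at $p\in\{2,3\}$. Let $K$ be an abelian number field, real if $p=2$. Put $K_n=K\Q_n$ and $d=[K\Q_\infty:\Q_\infty]$, and let $p^{e_n}$ be the order of $\Sha(E/K_n)[p^\infty]$ modulo its maximal divisible subgroup. Then there are integers $c_0,c_1$ such that
\[e_n-e_{n-1}=d\,q_n+c_{n\bmod2}\qquad\text{for }n\gg0.\]
In particular, $e_n=\dfrac{d\,p^{n+1}}{p^2-1}+O(n)$.
\end{maintheorem}

\begin{theorem}\label{signed}
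Let $E/\Q$ have good supersingular reduction at an odd prime $p$.
\begin{enumerate}
\item[(a)] If $p=3$, then $\mu_\sharp^\eta=\mu_\flat^\eta=0$ for both characters $\eta$.
\item[(b)] For every $p$ and every $\eta$, both $(\X^\sharp)^\eta$ and $(\X^\flat)^\eta$ are torsion, and the two modest cases of \cite[Main Theorem 3.13]{Sp13} do not occur.
\item[(c)] For every $p$ and each $*\in\{\sharp,\flat\}$, we have $\mu_*^\eta=0$ for at least one even $\eta$ and at least one odd $\eta$.
\end{enumerate}
\end{theorem}

Part (b) proves the cotorsion conjecture \cite[Conjecture 2.8]{Sp13}, \cite[Conjecture 7.15]{Sp12}. It also shows that \eqref{alternating} is the only growth formula. For $p=3$, and so whenever $p$ is odd and $a_p\neq0$, it reads
\[e_n-e_{n-1}=q_n+\lambda_*-r_\infty.\]

The vanishing of the signed $\mu$-invariants is predicted by conjectures of Perrin-Riou \cite{PR} and Pollack \cite{Po}. Growth with the leading term of the Main Theorem was found over $\Q$ by Kurihara \cite{Ku}, and for $p=2$ by Kurihara and Otsuki \cite{KO}, under hypotheses which include that $L(E,1)/\Omega_E$ is a $p$-adic unit. Recently, vanishing has been proved for a fixed curve at all but finitely many primes \cite{Gr}; see also Pa\c{s}ol and \c{T}urca\c{s} \cite{PT}. We fix the prime and treat all curves. The formulas of Kobayashi and Sprung have been extended to other settings by Lei and Lim \cite{LL}, I\c{s}\i k and Lei \cite{IL}, and Forr\'as and Lei \cite{FL}, with $\mu$-invariants remaining in the answer. We do \emph{not} prove $\mu_\sharp=\mu_\flat=0$ for $p\ge5$; the last section explains the obstacle.

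The proof has an analytic and an algebraic half. The analytic half shows that modular symbols with denominator $p^n$ cannot all vanish modulo $p$, even when the parity of $n$ is prescribed. The closest earlier work known to us is that of Kim and Sun \cite{KS}, who studied the homology classes generated by such symbols with a view to analytic $\mu$-invariants. That strategy is theirs, and we claim no priority for the analytic statement over $\Q$ when $a_3=0$. Our argument plays two coprime multiplicative orders against each other, a device from the congruence subgroup problem \cite{Me,Se70,Va}.

The algebraic half applies Kolyvagin's derivative construction to Kato's Euler system. The usual integral bounds \cite[Theorem 13.4]{Ka}, \cite{Ru} need $p\ne2$ and a transvection in the image of Galois, and so miss some of our curves. We use instead primes whose Frobenius acts as a scalar, and work modulo the square of a nonzero element of $\F_p[[X]]$.

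\medskip
\noindent\textbf{Organization of Paper.} Section \ref{background} collects what we need about Mazur-Tate elements, dual exponentials and Kato's classes. Section \ref{ideas} deduces both theorems from two propositions. The Nonvanishing Proposition is proved in Section \ref{proofnv}, and the Fine Selmer Proposition in Section \ref{prooffine}. Section \ref{relation} compares the results with the conjectures.

\section{Mazur-Tate Elements and Zeta Elements}\label{background}

In this section $p$ is any prime of good supersingular reduction. Fix embeddings of $\overline\Q$ into $\C$ and $\overline\Q_p$, and normalize $\ord_p(p)=1$. Let $N$ be the conductor of $E$, $f$ its newform, $\omega$ a N\'eron differential, and $T$ its $p$-adic Tate module. The representation $E[p]$ of $G_{\Q_p}$ is absolutely irreducible \cite[\S1.11]{Se72}. Hence $E$ has no point of order $p$ over any abelian extension of $\Q$ or $\Q_p$.

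Put $\bp=p$ for odd $p$ and $\bp=4$ for $p=2$, so that $\Z_p^\times=\Delta\times(1+\bp\Z_p)$ with $\Delta$ finite. Write $\Gamma_n=\Gal(\Q_n/\Q)$ and
\[\Lambda=\Z_p[[\Gal(\Q_\infty/\Q)]]=\Z_p[[X]],\qquad\omega_n=(1+X)^{p^n}-1,\qquad\Phi_n=\omega_n/\omega_{n-1}.\]
A Dirichlet character is \emph{of the first kind} if it has the form $\xi=\eta\psi$, where $\eta$ is a character of $\Delta$ and $\psi$ is primitive of conductor prime to $p$. For $n\ge1$, a character \emph{of level $n$} is a product $\rho=\xi\chi$, with $\xi$ of the first kind and $\chi$ a character of $\Gamma_n$ of order $p^n$. Its Gauss sum $\tau(\rho)$ has valuation
\[v_n:=\tfrac12\ord_p(\bp p^n).\]

\subsection{Mazur-Tate elements}
Define $\Omega^\pm$ by requiring that $\omega\pm\overline\omega$ map $H_1(E(\C),\Z)$ onto $\Z\Omega^\pm$. For $x\in\mathbb P^1(\Q)$, put
\[[x]^\pm=\frac{2\pi i}{\Omega^\pm}\left(\int_\infty^xf(z)\,dz\pm\int_\infty^{-x}f(z)\,dz\right).\]
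The Manin constant is prime to $p$ by \cite{AU}, and $E$ has no $p$-isogeny. The cusps map to torsion points defined over abelian fields, and these have order prime to $p$. So each function $[\,\cdot\,]^\pm$ takes values in $\Z_{(p)}$ and is nonzero modulo $p$. For a prime $\ell$ we have the Hecke relation
\begin{equation}\label{hecke}
\sum_{j=0}^{\ell-1}\left[\frac{x+j}{\ell}\right]^\pm=a_\ell[x]^\pm-b_\ell[\ell x]^\pm,
\end{equation}
where $b_\ell=0$ if $\ell\mid N$ and $b_\ell=1$ otherwise.

Let $\xi=\eta\psi$ be of the first kind, with $\psi$ of conductor $m$. Let $\OO$ be the ring of integers of a finite extension of $\Q_p$ containing its values, and $\gp$ the maximal ideal. Following \cite{MT}, put
\[\theta_n(\xi)=\sum_{a\in(\Z/m\bp p^n)^\times/\pm1}\xi(a)\left[\frac{a}{m\bp p^n}\right]^{\xi(-1)}\sigma_a\ \in\ \OO[\Gamma_n]=\OO[[X]]/(\omega_n).\]
For $n\ge1$ and $\rho=\xi\chi$ of level $n$, Birch's formula and \eqref{hecke} give
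\begin{gather}
\chi(\theta_n(\xi))=\pm\,\tau(\rho)L(E,\overline\rho,1)/\Omega^{\rho(-1)},\label{birch}\\
\theta_{n+1}(\xi)\equiv a_p\theta_n(\xi)-\Phi_n\theta_{n-1}(\xi)\pmod{\omega_n}.\label{threeterm}
\end{gather}

\subsection{Dual exponentials}
From now on, $K$ is a subfield of $\Q(\mu_{m\bp})$ for some $m$ prime to $p$, and $K$ is real if $p=2$. This is no loss for the Main Theorem, since any field allowed there has the same layers $K_n$, for large $n$, as a field of this kind. Put
\[G=\Gal(K/\Q),\qquad d=\#G,\qquad G_n=\Gal(K_n/\Q)=G\times\Gamma_n,\qquad k_n=K_n\otimes\Q_p.\]
Let $O_n$ be the maximal order of $k_n$ and $\gm_n$ its radical. For $x\in k_n$, let $R_\rho(x)$ be the image of $\sum_{\sigma\in G_n}\rho(\sigma)\sigma(x)$ in $\overline\Q_p$.

By local duality, $Q_n:=H^1(k_n,T)/\widehat E(\gm_n)$ is the $\Z_p$-dual of $\widehat E(\gm_n)$. The dual exponential $\exp^*$, taken with respect to $\omega$, identifies $Q_n$ with the lattice in $k_n$ dual to $\log\widehat E(\gm_n)$ under the trace form. For $y\in H^1(k_n,T)$ and a character $\rho$ of $G_n$ of level $n$, put
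\[w_\rho(y)=\ord_pR_\rho(\exp^*y)+v_n.\]

\begin{lemma}\label{local}
Let $n\ge1$ and $y\in H^1(k_n,T)$.
\begin{enumerate}
\item[(a)] We have $w_\rho(y)\ge0$ for every $\rho$ of level $n$.
\item[(b)] Corestriction $Q_n\to Q_{n-1}$ is surjective. If $I_n$ is its kernel and all the $w_\rho(y)$ are finite, then
\[\length_{\Z_p}\bigl(I_n/\omega_{n-1}\Z_p[G_n]y\bigr)=\sum_{\rho\text{ of level }n}w_\rho(y).\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta$ have order $\bp p^n$. Since $p\nmid m$, the ring $R=\Z[\mu_m]\otimes\Z_p$ has a normal basis generator $\alpha$, and the resolvents of $\alpha$ are units. We have $R[\zeta]=R[\zeta^p]\oplus P$, where $P$ is spanned by the conjugates of $\alpha\zeta$ and is killed by $\Phi_n$. Counting ranks shows that $P$ is free of rank one over $(\Lambda/\Phi_n)[(\Z/m)^\times\times\Delta]$. Let $\beta$ be the trace of $\alpha\zeta$ to $k_n$. Taking invariants, we get
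\begin{equation}\label{beta}
O_n=O_{n-1}\oplus(\Lambda/\Phi_n)[G]\,\beta,\qquad\ord_pR_\rho(\beta)=v_n\quad\text{for $\rho$ of level $n$}.
\end{equation}

(a) The coefficient of $t^j$ in the formal logarithm has valuation at least $-\ord_p(j)$, and that of $t^p$ is integral because the reduction is supersingular. As $(j-1)/(p-1)>\ord_p(j)$ for $j\ne1,p$, the logarithm maps the ideal $(\zeta_p-1)R[\zeta]$ onto itself. The trace dual of this ideal is $(\bp p^n)^{-1}R[\zeta]$. Restricting $y$ to $R[\zeta]\otimes\Q_p$, we find $\exp^*y\in(\bp p^n)^{-1}O_n$. Now apply \eqref{beta}.

(b) Since $\widehat E(\gm_n)$ is torsion-free, so is $\widehat E(\gm_n)/\widehat E(\gm_{n-1})$. This gives the surjectivity, and shows that $I_n$ is dual to this quotient. The logarithm is injective and maps $\gm_n^j$ onto itself for large $j$. So $\log\widehat E(\gm_n)$ has the same volume as $\gm_n$, and likewise for $n-1$. Therefore $\exp^*I_n$ has the same volume as the trace dual $J$ of $\gm_n/\gm_{n-1}=O_n/O_{n-1}$.

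By \eqref{beta}, the map $x\mapsto\sum_\sigma\Tr(x\cdot\sigma\beta)\sigma$ identifies $J$ with $\omega_{n-1}\Z_p[G_n]$. The image of $x$ has value $R_\rho(x)R_{\overline\rho}(\beta)$ at $\overline\rho$. Take $x=\omega_{n-1}\exp^*y$ and multiply these values over all $\rho$ of level $n$.
\end{proof}

\subsection{Kato's classes}
Let $\Sigma$ consist of $\infty$ and the primes dividing $pmN$. Write $G_\Sigma(\cdot)$ for the Galois group of the maximal extension unramified outside $\Sigma$, and put $\HH^i=\varprojlim_nH^i(G_\Sigma(K_n),T)$. For a prime $\ell\equiv1\pmod{2p^2}$, let $\Q(\ell)$ be the subfield of $\Q(\mu_\ell)$ of degree $p^2$. It is real. Fix $c>1$ prime to $6pm$ with $c\equiv1\pmod N$.

\begin{theorem}[Kato]\label{kato}
There is a class $z\in\HH^1$, and for almost all primes $\ell\equiv1\pmod{2p^2}$ a class $z_\ell\in\varprojlim_nH^1(G_{\Sigma\cup\{\ell\}}(K_n\Q(\ell)),T)$, with the following properties.
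\begin{enumerate}
\item[(a)] The corestriction of $z_\ell$ is $(1-a_\ell\ell^{-1}\sigma_\ell^{-1}+\ell^{-1}\sigma_\ell^{-2})z$.
\item[(b)] For each character $\rho$ of $G_n$, we have, up to a $p$-adic unit,
\[R_\rho(\exp^*z)=(c^2-c\overline\rho(c))^2\,L_\Sigma(E,\rho,1)/\Omega^{\rho(-1)}.\]
Here $z$ is projected to $H^1(k_n,T)$, and $L_\Sigma$ omits the Euler factors in $\Sigma$.
\end{enumerate}
\end{theorem}

\begin{proof}
We only have to check the normalization. The classes of \cite[(8.1.3)]{Ka} attached to elements of $\SL_2(\Z)$ are defined over the fields $\Q(\mu_t)$. They have coefficients in a stable lattice, which we may rescale to $T$ because $E[p]$ is irreducible. They satisfy (a) by \cite[Proposition 8.12]{Ka}. By \cite[Theorems 6.6 and 9.7]{Ka}, they satisfy (b) with $1/\Omega^\pm$ replaced by the ratio $\delta^\pm/\omega^\pm$. Here $\delta\in H^1(E(\C),\Z_{(p)})$ depends on the element of $\SL_2(\Z)$, and $\pm$ denotes projection to an eigenspace of complex conjugation. These $\delta$ generate the lattice \cite[Theorem 13.6]{Ka}, so by taking linear combinations we may prescribe $\delta$. Note that $\omega^\pm$ is $\Omega^\pm/2$ times a generator of $H^1(E(\C),\Z)^\pm$.

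For odd $p$, choose $\delta$ so that both $\delta^+$ and $\delta^-$ are generators, and corestrict.

For $p=2$, let $\delta$ generate the plus part. The difference between each class and its complex conjugate then has zero dual exponential. These differences form a norm-compatible system in the compact Selmer groups of the fields $\Q(\mu_{2^nt})$. Those groups are torsion-free, and have bounded rank by \cite[Theorem 14.2]{Ka} and \cite{Ro}. As there is no $2$-torsion on $E$ over these fields, restriction identifies each group with the Galois invariants of the next. So the groups stabilize, corestriction becomes multiplication by $2$, and the differences vanish. Thus the classes descend uniquely to the real subfields, compatibly with (a). This halves the sum in (b) and cancels the $2$ in $\delta^+/\omega^+=\pm2/\Omega^+$. Now corestrict.
\end{proof}

\section{The Main Ideas}\label{ideas}

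\subsection{Modular symbols keep the valuations of $L$-values small}

\begin{definition}
Let $\nu\in\Z/2\Z$. A character $\xi$ of the first kind is \emph{$\nu$-good} if $\theta_n(\xi)\not\equiv0\pmod\gp$ for some $n\ge1$ of parity $\nu$. It is \emph{good} if it is $\nu$-good for some $\nu$.
\end{definition}

\begin{proposition}[Nonvanishing Proposition]\label{nv}
Fix a primitive character $\psi$ of conductor prime to $p$, a parity $\nu$, and a sign. Then there is a character $\eta$ of $\Delta$, with $\eta(-1)$ of that sign, such that $\eta\psi$ is $\nu$-good.

In particular, if $p\le3$, so that $\Delta=\{\pm1\}$, then every character of the first kind is $\nu$-good for both $\nu$.
\end{proposition}

Section \ref{proofnv} contains the proof. One nonzero layer controls all higher layers of the same parity:

\begin{lemma}\label{valuation}
Let $\xi$ be a $\nu$-good character of $G$. There is an integer $c(\xi,\nu)$ such that, for all large $n$ of parity $\nu$ and all $\chi$ of order $p^n$,
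\[\varphi_n\,w_{\overline\xi\chi}(z)=q_n+c(\xi,\nu).\]
In particular $w_{\overline\xi\chi}(z)<1$ for all large $n$ of parity $\nu$.
\end{lemma}

\begin{proof}
Choose $n_0$ of parity $\nu$ with $\theta_{n_0}(\xi)\not\equiv0\pmod\gp$. Modulo $\gp$ it is a unit times $X^\lambda$, with $\lambda<p^{n_0}$. Since $p\mid a_p$, induction with \eqref{threeterm} shows that for $n\ge n_0$ of parity $\nu$, every lift of $\theta_n(\xi)$ to $\OO[[X]]$ is congruent modulo $p$ to
\[\pm\Phi_{n-1}\Phi_{n-3}\cdots\Phi_{n_0+1}\,h,\qquad\text{for some }h\equiv\theta_{n_0}(\xi)\pmod{\omega_{n_0}}.\]
For large $n$, the value of this product at a character of order $p^n$ has valuation
\[\frac{\varphi_{n-1}+\varphi_{n-3}+\dots+\varphi_{n_0+1}+\lambda}{\varphi_n}=\frac{q_n-q_{n_0}+\lambda}{\varphi_n}.\]
This tends to $p/(p^2-1)<1$, so it is also the valuation of the value of $\theta_n(\xi)$.

Now compare \eqref{birch} with Theorem \ref{kato}(b). The extra factors, coming from $c$ and from the primes of $\Sigma$ other than $p$, are values of polynomials with unit constant term in nontrivial elements of $\Gal(\Q_\infty/\Q)$. Such a polynomial is nonzero in $(\OO/\gp)[[X]]$. So each factor adds a constant to $\varphi_nw_{\overline\xi\chi}(z)$ for large $n$.
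\end{proof}

\subsection{Small valuations keep the fine Selmer group small}
Let $\Sel_0(K_n)$ be the subgroup of $H^1(K_n,E[p^\infty])$ of classes which vanish at every place, including the real ones. Let $\X_{0,n}$ be its Pontryagin dual, and put
\[\X_0=\varprojlim_n\X_{0,n},\qquad Z=\Lambda[G]z\subset\HH^1.\]

\begin{proposition}[Fine Selmer Proposition]\label{fine}\leavevmode
\begin{enumerate}
\item[(a)] Let $p$ be odd and $K=\Q(\mu_p)$. If $\eta$ is good, then $\X_0^\eta$ is finitely generated over $\Z_p$.
\item[(b)] Suppose every character of $G$ is good. Then $\HH^1$ and $Z$ are free $\Lambda$-modules of rank $d$, and both $\X_0$ and $\HH^1/Z$ are finitely generated over $\Z_p$.
\end{enumerate}
\end{proposition}

This is proved in Section \ref{prooffine}.

\subsection{The $\sharp/\flat$-Selmer groups leave no room for modesty}

\begin{proof}[Proof of Theorem \ref{signed}]
Take $K=\Q(\mu_p)$. We use three facts about the Coleman maps $\Col^\sharp,\Col^\flat$, which take values in $\Lambda[\Delta]$.

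First, there is an exact sequence \cite[Proposition 7.19]{Sp12}
\begin{equation}\label{pt}
(\HH^1)^\eta\longrightarrow(\operatorname{Im}\Col^*)^\eta\longrightarrow(\X^*)^\eta\longrightarrow\X_0^\eta\longrightarrow0.
\end{equation}
Second, let $P_n(z)\in\Z_p[G_n]$ be the pairing of $z$ with the conjugates of Kobayashi's local point of level $n$. By \cite[Theorems 2.3 and 2.4]{Sp13}, it is the first entry, modulo $\omega_n$, of
\[-(\Col^\sharp z,\ \Col^\flat z)\begin{pmatrix}a_p&1\\-\Phi_1&0\end{pmatrix}\cdots\begin{pmatrix}a_p&1\\-\Phi_n&0\end{pmatrix}\begin{pmatrix}a_p&1\\-1&0\end{pmatrix}^{-1}.\]
Third, for $\rho$ of level $n$ we have $\rho(P_n(z))=\tau(\rho)R_{\overline\rho}(\exp^*z)$; see \cite[\S8]{Ko} and \cite[\S6]{Sp12}. This has valuation $w_{\overline\rho}(z)$.

Modulo $p$ the matrices above are antidiagonal. So $P_n(z)$ is congruent modulo $p$ to a multiple of $\Col^\sharp z$ for odd $n$, and to a multiple of $\Col^\flat z$ for even $n$.

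Let $\eta$ be $\nu$-good, and let $*$ be $\sharp$ or $\flat$ according as $\nu$ is odd or even. By the last assertion of Lemma \ref{valuation}, the $\eta$-component of $\Col^*z$ is not divisible by $p$. Hence the first map in \eqref{pt} has a cokernel which is finitely generated over $\Z_p$. By Proposition \ref{fine}(a), the same is true of $(\X^*)^\eta$. That is, $\mu_*^\eta=0$.

The Nonvanishing Proposition now gives (a) and (c). For (b), either $p=3$ and (a) applies, or $a_p=0$. In the second case both modules are torsion by \cite{Ko}, and the modest cases are excluded by their definition.
\end{proof}

\subsection{The $L$-values thus dictate the growth: Main Theorem}
We use Kobayashi's bookkeeping device. Let $(M_n)$ be an inverse system of finitely generated $\Z_p$-modules. If $\pi:M_n\to M_{n-1}$ has finite kernel and cokernel, its \emph{Kobayashi rank} is
\[\nabla M_n=\length\ker\pi-\length\coker\pi+\rank M_{n-1}.\]
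If two systems in a short exact sequence have a Kobayashi rank, then so does the third, and $\nabla$ is additive. For a $\Lambda$-module $M$ which is finitely generated over $\Z_p$, we have $\nabla(M/\omega_nM)=\lambda(M)$ for large $n$ \cite[Lemmas 10.4 and 10.5]{Ko}.

Call a system \emph{negligible} if $M_n$ is eventually a fixed module and $\pi$ is multiplication by $p$. Such a system has $\nabla=0$. For any finitely generated $\Lambda$-module $M$, the system $M[\omega_n]$ with transition maps $\Phi_n$ is negligible.

\begin{proof}[Proof of Main Theorem \ref{main}]
Since $p\le3$, Lemma \ref{valuation} applies to all characters and both parities, and Proposition \ref{fine}(b) holds. Let $\X_n$ be the dual of the $p^\infty$-Selmer group of $E/K_n$, and put $Y_n=\coker(\HH^1\to Q_n)$.

\emph{Step 1: computing $\nabla Y_n$.} Choose $n_0$ so that $w_\rho(z)$ is finite for all $\rho$ of level greater than $n_0$. Put $H_n=\ker(\HH^1\to Q_n)$, and let $n>n_0$. The map $\HH^1/\Phi_n\to(Q_n/\Phi_n)\otimes\Q_p$ is injective: its source is torsion-free of rank $d\varphi_n$, and the image of $Z$ spans its target, which has that dimension. Thus $H_n\subset\Phi_n\HH^1$. Since $\Phi_n$ kills $I_n$ and acts as $p$ on the torsion-free module $Q_{n-1}$, we get $H_n=\Phi_nH_{n-1}$.

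The map $Y_n\to Y_{n-1}$ is therefore surjective, and its kernel is the quotient of $I_n$ by the sublattice $H_{n-1}/\Phi_nH_{n-1}$, which has finite index. In particular
\[\rank Y_{n-1}=\rank Y_{n_0}=dp^{n_0}-\rank(\HH^1/H_{n_0}).\]
The $\Lambda$-module $H_{n-1}$ is free, because $\HH^1/H_{n-1}$ is free of finite rank over $\Z_p$. It contains $\omega_{n-1}Z$, with quotient isomorphic to $H_{n_0}/\omega_{n_0}Z$. This quotient has $\mu$-invariant zero and $\lambda$-invariant $\lambda(\HH^1/Z)+\rank Y_{n_0}$. For large $n$, that number is the colength of $\omega_{n-1}Z$ in $H_{n-1}/\Phi_nH_{n-1}$. Lemma \ref{local}(b) now gives
\[\nabla Y_n=\sum_{\rho\text{ of level }n}w_\rho(z)-\lambda(\HH^1/Z).\]

\emph{Step 2: computing $\nabla\X_n$.} Global duality gives the exact sequence
\[H^1(G_\Sigma(K_n),T)\to Q_n\to\X_n\to\X_{0,n}\to0,\]
and descent gives
\[0\to\HH^1/\omega_n\to H^1(G_\Sigma(K_n),T)\to\HH^2[\omega_n]\to0.\]
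So the kernel of $Y_n\to\X_n$ is the quotient of $\HH^2[\omega_n]$ by the image of the compact Selmer group of $K_n$. Restriction induces the inclusion $\HH^2[\omega_{n-1}]\subset\HH^2[\omega_n]$, so these images increase and stabilize. Corestriction induces $\Phi_n$. Hence the kernels form a negligible system.

Let $\HH^2_{\mathrm{loc}}=\varprojlim_n\bigoplus_{v\mid\Sigma}H^2(K_{n,v},T)$. As $E(K_n)[p]=0$, global duality gives an exact sequence $0\to\X_0\to\HH^2\to\HH^2_{\mathrm{loc}}\to0$, and its analogue at each layer. The two $H^2$-terms at layer $n$ are the quotients of $\HH^2$ and $\HH^2_{\mathrm{loc}}$ by $\omega_n$. (For $p=2$ the terms in degree three are sums of copies of $\Lambda/2$, and have no $\omega_n$-torsion.) So
\[\HH^2[\omega_n]\to\HH^2_{\mathrm{loc}}[\omega_n]\to\X_0/\omega_n\to\X_{0,n}\to0\]
is exact, and $\nabla\X_{0,n}=\lambda(\X_0)$ for large $n$. Altogether, $\nabla\X_n$ is defined for large $n$ and equals $\nabla Y_n+\lambda(\X_0)$.

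\emph{Step 3.} The maps $\X_n\to\X_{n-1}$ are surjective, again because $E(K_n)[p]=0$. By Step 2 their kernels are eventually finite, so $\rank\X_n$ is eventually a constant $s_\infty$. The torsion subgroup of $\X_n$ has order $p^{e_n}$. Hence $\nabla\X_n=e_n-e_{n-1}+s_\infty$, and
\[e_n-e_{n-1}=\sum_{\rho\text{ of level }n}w_\rho(z)+\lambda(\X_0)-\lambda(\HH^1/Z)-s_\infty.\]
By Lemma \ref{valuation}, the sum equals $dq_n+\sum_\xi c(\xi,n\bmod2)$.
\end{proof}

\section{Proof of the Nonvanishing Proposition}\label{proofnv}

Let $k$ be a finite field of characteristic $p$.

\begin{definition}
A \emph{symbol} of level $M$ and character $\varepsilon:(\Z/M)^\times\to k^\times$ is a function $F:\mathbb P^1(\Q)\to k$ such that $F(\infty)=0$ and
\[F(\gamma x)-F(\gamma y)=\varepsilon(\gamma)\bigl(F(x)-F(y)\bigr)\qquad\text{for all }\gamma\in\Gamma_0(M).\]
Here $\varepsilon$ is evaluated on the lower right entry. A symbol has period $1$. For a function $B$ of period $1$, put $UB(x)=\sum_{j\bmod p}B((x+j)/p)$. We call $F$ \emph{supersingular} if $p\nmid M$ and $UF(x)=uF(px)$ for some constant $u\in k^\times$.
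\end{definition}

By \eqref{hecke}, the reductions of $[\,\cdot\,]^\pm$ are nonzero supersingular symbols.

\begin{lemma}\label{boundary}
Let $F$ be a supersingular symbol, and put $D(x)=F(p^2x)-F(x)$. If $F$ or $D$ is constant on the orbits of a congruence subgroup, then $F=0$.
\end{lemma}

\begin{proof}
Let $B$ have period $1$ and be constant on the orbits of $\Gamma(p^eM')$, where $e\ge1$ and $p\nmid M'$. Let $x=a/b$ in lowest terms, with $p^e\mid b$. The $p$ fractions $(a+jM'b)/(pb)$, for $0\le j<p$, are in lowest terms, and their numerators are congruent modulo $p^eM'$. They lie in a single orbit, so $UB(x)=0$.

Now $UF(x)=uF(px)$, and $UD(x)=pF(px)-uF(px)=-uF(px)$. In either case we conclude that $F(y)=0$ whenever $\ord_p(y)$ is sufficiently negative. If $\ord_p(y)\le0$, the identity $F(y)=u^{-1}UF(y/p)$ expresses $F(y)$ through values at points of valuation $\ord_p(y)-2$. By induction, $F(y)=0$ for $\ord_p(y)\le0$. For the remaining $y$, use $F(y)=F(y+1)$.
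\end{proof}

\subsection{Two coprime periods}
The next proposition contains the central idea. We cut the path from $\infty$ to $a/p^n$ into two pieces, each of which depends periodically on $n$, and arrange for the two periods to be coprime.

\begin{proposition}\label{periods}
Let $F$ be a supersingular symbol and $\nu\in\{0,1\}$. Suppose that $F(a/p^n)=0$ for all $a$ prime to $p$ and all large $n\equiv\nu\pmod2$. Then $F=0$.
\end{proposition}

\begin{proof}
Let $F$ have level $M$ and character $\varepsilon$. Put $h=\#(\Z/M)^\times$ and $M'=4hMp^2$.

\emph{Step 1: a reciprocity law.} Let $r,s$ be distinct primes not dividing $pM$, and let $q=p^{\nu+2j}$ with $j$ large. Choose integers $a,b$ with $qb-as=r$. Then $p\nmid a$, so there is a matrix
\[\gamma=\begin{pmatrix}\alpha&a\\M\beta&q\end{pmatrix}\in\Gamma_0(M).\]
It sends $0$ to $a/q$. It sends $r/s'$ to $b/s$, where $s'=\alpha s-M\beta b$. Note that $qs'=s-M\beta r$. Since $F(a/q)=0$, we obtain
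\begin{equation}\label{reciprocity}
F\Bigl(\frac bs\Bigr)=\varepsilon(q)\left(F\Bigl(\frac r{s'}\Bigr)-F(0)\right),\qquad qb\equiv r\ (\mathrm{mod}\ s),\quad qs'\equiv s\ (\mathrm{mod}\ Mr).
\end{equation}
The left side depends only on $b$ modulo $s$. As a function of $j$, it therefore has period $(s-1)/2$ when $s$ is odd. The matrix $\left(\begin{smallmatrix}1&0\\M&1\end{smallmatrix}\right)$ fixes $0$ and sends $r/s'$ to $r/(s'+Mr)$. So the right side depends only on $q$ modulo $Mr$, and has period $h(r-1)$ in $j$.

\emph{Step 2: choosing the primes.} Let $s\equiv-1\pmod{M'}$ be prime. Then $(s-1)/2$ is odd and prime to $h$. By Dirichlet's theorem, every nonzero class modulo $s$ contains a large prime $r$ with $r\equiv2\pmod{(s-1)/2}$. For such $r$ the two periods are coprime, so both sides of \eqref{reciprocity} are independent of $j$. Lowering $j$ by one multiplies $b$ by $p^2$ modulo $s$. With $D$ as in Lemma \ref{boundary}, we have shown that
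\begin{equation}\label{invariance}
D(b/s)=0\qquad\text{for all primes }s\equiv-1\ (\mathrm{mod}\ M')\text{ and all $b$ prime to $s$}.
\end{equation}

\emph{Step 3.} We have $D(0)=0$. Since $Mp^2\mid M'$, it follows that
\[D(\gamma x)-D(x)=D(\gamma0)\qquad\text{for }\gamma\in\Gamma(M').\]
Let $(b,t)$ be the second column of $\gamma$, so that $\gamma0=b/t$. If $b=0$, then $D(\gamma0)=0$. Otherwise, Dirichlet's theorem gives an integer $i$ and a large prime $s$ with $t+iM'b=-s$. Then $s\equiv-1\pmod{M'}$. The matrix $\left(\begin{smallmatrix}1&0\\iM'&1\end{smallmatrix}\right)$ fixes $0$, so it leaves $D$ invariant. Hence $D(b/t)=D(-b/s)=0$ by \eqref{invariance}.

Thus $D$ is constant on the orbits of $\Gamma(M')$, and Lemma \ref{boundary} gives $F=0$.
\end{proof}

\subsection{Twisting does not destroy a symbol}
This subsection is needed only when $\psi\ne1$, so not for $K\subset\Q(\mu_p)$. Let $\psi$ be primitive of conductor $m$ prime to $p$. Take $k=\OO/\gp$, with $\OO$ large enough to contain $\mu_m$. Let $F$ be the reduction of $[\,\cdot\,]^+$ or $[\,\cdot\,]^-$, and put
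\[F_\psi(x)=\sum_{i\bmod m}\psi(i)F(x+i/m).\]
The usual computation for twists shows that $F_\psi$ is a symbol of level $Nm^2$ and character $\psi^{-2}$. By \eqref{hecke}, we have $UF_\psi(x)=-\psi(p)^{-2}F_\psi(px)$. So $F_\psi$ is supersingular. The next proof is a form of Ihara's lemma.

\begin{lemma}\label{twist}
We have $F_\psi\neq0$.
\end{lemma}

\begin{proof}
Decompose $F$ into eigenfunctions for translation by $1/m$. Passing to $F_\psi$ multiplies each component by a Gauss sum, which is a unit when the eigenvalue has exact order $m$. The sum of the components with such eigenvalues is $\prod_{\ell\mid m}(1-\pi_\ell)F$, where $\pi_\ell$ averages over translations by $\ell^{-1}\Z/\Z$. It suffices to show that this is nonzero.

We apply the factors one at a time. Each factor $1-\pi_\ell$ produces a supersingular symbol with trivial character, and preserves the relations \eqref{hecke} at primes other than $\ell$. So let $F'$ be a supersingular symbol of level $M$ and trivial character which satisfies \eqref{hecke} at $\ell$, and suppose $F'=\pi_\ell F'$. We must show that $F'=0$.

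The function $F'$ has period $1/\ell$, so \eqref{hecke} becomes $\ell F'(x/\ell)=a_\ell F'(x)-b_\ell F'(\ell x)$. By induction, $F'$ has period $\ell^{-j}$ for all $j$. Let $\mathcal G\subset\SL_2(\Z[1/\ell])$ be the group of matrices with lower left entry in $M\Z[1/\ell]$. It is dense in $\SL_2(\Q_\ell)$, and $\Gamma_0(M)$ is open in it for the $\ell$-adic topology. The elements of $\mathcal G$ which preserve all differences $F'(x)-F'(y)$ thus form an open and closed subgroup. Its closure in $\SL_2(\Q_\ell)$ is open and contains all upper unipotent matrices, so it is $\SL_2(\Q_\ell)$. Hence this subgroup is $\mathcal G$.

Consequently $g\mapsto F'(g\infty)$ is a homomorphism $\mathcal G\to k$. By the congruence subgroup property of $\SL_2(\Z[1/\ell])$ \cite{Me,Se70}, its kernel contains a congruence subgroup of $\SL_2(\Z)$. The function $F'$ is constant on the orbits of that subgroup, and Lemma \ref{boundary} applies.
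\end{proof}

\begin{proof}[Proof of the Nonvanishing Proposition \ref{nv}]
All the characters $\eta\psi$ under consideration have the same sign. Let $F$ be the reduction of the modular symbol of that sign. Let $b$ be prime to $p$. By the Chinese remainder theorem, the coefficient of $\sigma_{bm}\in\Gamma_n$ in $\theta_n(\eta\psi)$ reduces to
\begin{equation}\label{teich}
\eta(m)\psi(\bp p^n)\sum_{\zeta\in\Delta/\pm1}\eta(\zeta)F_\psi\Bigl(\frac{\zeta b}{\bp p^n}\Bigr).
\end{equation}
Suppose that no $\eta\psi$ is $\nu$-good. The order of $\Delta/\pm1$ is prime to $p$, so orthogonality of characters gives $F_\psi(b/\bp p^n)=0$ for all such $b$ and all $n\ge1$ of parity $\nu$. By Proposition \ref{periods}, $F_\psi=0$. This contradicts Lemma \ref{twist}.
\end{proof}

\section{Proof of the Fine Selmer Proposition}\label{prooffine}

Let $k$ be a finite field containing the reductions of the values of all characters of $G$. Put $\Lb=k[[X]]$, and let $\kappa:G_\Q\to\Lb^\times$ be the tautological character of $\Gal(\Q_\infty/\Q)$. Write $G_\Sigma=G_\Sigma(\Q)$.

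Let $\mathcal K$ be the image of $H^1(\R,T)$ in $H^1(\R,E[p])$. It is also the kernel of the map to $H^1(\R,E[p^\infty])$, so it is isotropic for the local pairing. It is zero for odd $p$. For a finite $k[G]$-module $W$, let
\[\mathcal S(W)\subset H^1\bigl(G_\Sigma,E[p]\otimes W\otimes_k\Lb(\kappa)\bigr)\]
consist of the classes which vanish at the finite places of $\Sigma$ and lie in $\mathcal K\otimes W\otimes_k\Lb$ at $\infty$. This makes sense for $p=2$ because $K$ is real.

\subsection{Kolyvagin's argument with scalar Frobenius elements}
Let $\xi$ be a character of $G$ of order prime to $p$. Put
\[\Psi=\xi\kappa:G_\Q\to\Lb^\times,\qquad A=E[p]\otimes\Lb(\Psi^{-1}),\qquad A'=E[p]\otimes\Lb(\Psi).\]
The Weil pairing gives a perfect pairing $\langle\ ,\ \rangle:A\times A'\to\mu_p\otimes\Lb$. The modules $H^1(G_\Sigma,A)$ and $H^1(G_\Sigma,A')$ are torsion-free over $\Lb$, since $A/XA$ and $A'/XA'$ have no invariants. By Shapiro's lemma, $z$ has an image $\overline z\in H^1(G_\Sigma,A)$.

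\begin{lemma}\label{nonzero}
If $\xi$ is good, then $\overline z\ne0$.
\end{lemma}

\begin{proof}
After corestriction we may assume that $p\nmid\#G$; this changes neither $\overline z$ nor $w_{\overline\xi\chi}(z)$. Extend scalars to the Witt vectors of $k$. If $\overline z=0$, then the $\xi$-component of $z$ is divisible by $p$. Lemma \ref{local}(a) then gives $w_{\overline\xi\chi}(z)\ge1$ for all nontrivial $\chi$. This contradicts Lemma \ref{valuation}.
\end{proof}

\begin{proposition}\label{euler}
If $\overline z\ne0$, then $\mathcal S(\xi)=0$.
\end{proposition}

\begin{proof}
Let $s\in\mathcal S(\xi)\subset H^1(G_\Sigma,A')$. Fix cocycles representing $\overline z$ and $s$. Put $L=K(E[p],\mu_{p^\infty})$. On $G_L$, both cocycles are $G_\Q$-equivariant homomorphisms. We first prove that
\begin{equation}\label{isotropic}
\langle\overline z(\tau),s(\tau)\rangle=0\qquad\text{for all }\tau\in G_L.
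\end{equation}

\emph{Step 1: choosing a prime.} Fix $\tau$ and $j\ge1$. By Chebotarev's theorem there is a prime $\ell$ as in Theorem \ref{kato}, with a Frobenius element $\mathrm{Fr}$, such that $\mathrm{Fr}$ is trivial on $K(E[p],\mu_{2p^2})$ and such that $\Psi$, $\overline z$ and $s$ take the same values modulo $X^j$ at $\mathrm{Fr}$ as at $\tau$. Put
\[\delta=1-\Psi(\mathrm{Fr})^{-1}\in X^j\Lb.\]
We have $\delta\neq0$, because $\ell$ does not split completely in $\Q_\infty$. On $A$, the operator $\mathrm{Fr}-1$ is the scalar $-\delta$. Since $a_\ell\equiv2$ and $\ell\equiv1\pmod p$, the Euler factor in Theorem \ref{kato}(a) becomes $\delta^2$.

\emph{Step 2: the derivative class.} Let $P=\Gal(\Q(\ell)/\Q)$, and write $\F_p[P]=\F_p[\epsilon]/(\epsilon^{p^2})$, where $1+\epsilon$ generates $P$. The class $z_\ell$ gives a class in $H^1(\Q,A\otimes\F_p[P])$. Reduce it modulo $\epsilon^2$. An element $g$ acts on $\F_p[\epsilon]/(\epsilon^2)$ by $1+\epsilon\,t(g)$, where $t:G_\Q\to\F_p$ is a homomorphism ramified at $\ell$. By the norm relation, we may represent the reduced class by a cocycle
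\[\delta^2\overline z+\epsilon y.\]
The cocycle condition says that $y(gh)=y(g)+gy(h)+\delta^2t(g)\,g\overline z(h)$. So $y$ defines a class in $H^1(G_{\Sigma\cup\{\ell\}},A/\delta^2A)$. At $\infty$ it lies in $\mathcal K\otimes\Lb/\delta^2$, because $z_\ell$ has coefficients in $T$ and $\Q(\ell)$ is real.

\emph{Step 3: its ramification at $\ell$.} Let $I$ be the inertia group at $\ell$. It surjects onto $P$, so $H^1(I,A\otimes\F_p[P])\cong A(-1)$. This has no Frobenius invariants, as $\delta\ne0$. Hence, locally at $\ell$, our class comes from the submodule of $I$-invariants, which is $\epsilon^{p^2-1}A$. That submodule vanishes modulo $\epsilon^2$.

So on the decomposition group, $\delta^2\overline z+\epsilon y$ is the coboundary of some $b_0+\epsilon b_1$. Evaluating at $\mathrm{Fr}$ gives $\delta^2\overline z(\mathrm{Fr})=-\delta b_0$, whence $b_0=-\delta\overline z(\mathrm{Fr})$. Evaluating at $\sigma\in I$ gives
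\[y(\sigma)=t(\sigma)b_0=-t(\sigma)\,\delta\,\overline z(\mathrm{Fr}).\]

\emph{Step 4: reciprocity.} The local invariants of $y\cup s$ add up to zero in $\Lb/\delta^2$. They vanish outside $\Sigma\cup\{\ell\}$, where both classes are unramified. They vanish in $\Sigma$ by the definition of $\mathcal S(\xi)$. At $\ell$ the class $s$ is unramified, so the invariant is obtained by pairing the value of $y$ on a generator of tame inertia with $s(\mathrm{Fr})$. Therefore
\[\delta\,\langle\overline z(\mathrm{Fr}),s(\mathrm{Fr})\rangle\equiv0\pmod{\delta^2}.\]
It follows that $\langle\overline z(\tau),s(\tau)\rangle\equiv0\pmod{X^j}$. As $j$ was arbitrary, \eqref{isotropic} holds.

\emph{Step 5.} Choose $g\in G_\Q$ which is trivial on $K(E[p],\mu_\bp)$ and has $\kappa(g)\ne1$. It acts on $A$ and $A'$ by the scalars $\kappa(g)^{-1}$ and $\kappa(g)$. Its image in $\Gal(L/\Q)$ is central, so $\kappa(g)-1$ kills $H^1(L/\Q,A)$ and $H^1(L/\Q,A')$. By torsion-freeness, restriction to $G_L$ is injective on $H^1(G_\Sigma,A)$ and on $H^1(G_\Sigma,A')$.

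Polarizing \eqref{isotropic}, we get for $\tau,\tau'\in G_L$
\[\langle\overline z(\tau),s(\tau')\rangle+\langle\overline z(\tau'),s(\tau)\rangle=0.\]
Replacing $\tau$ by $g\tau g^{-1}$ multiplies the first term by $\kappa(g)^{-1}$ and the second by $\kappa(g)$. Since $\kappa(g)^2\ne1$, each term is zero. The set $\overline z(G_L)$ is nonzero and Galois stable, so it spans $A\otimes k((X))$ by absolute irreducibility. Hence $s(G_L)=0$, and $s=0$.
\end{proof}

\subsection{Putting the characters together}

\begin{proof}[Proof of the Fine Selmer Proposition \ref{fine}]
Put $K_\infty=K\Q_\infty$. The dual of $\X_0/p$ consists of the classes in $H^1(G_\Sigma(K_\infty),E[p])$ which die in $H^1(K_{\infty,v},E[p^\infty])$ at each place $v$ above $\Sigma$. At a real place, this says that the class lies in $\mathcal K$. There are only finitely many finite places above $\Sigma$, and at each of them the condition defines a finite subgroup. By Shapiro's lemma and the sequence $0\to\Lb\to k((X))\to k((X))/\Lb\to0$, we obtain
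\[\rank_{\F_p[[X]]}\X_0/p=\rank_{\Lb}\mathcal S(k[G]).\]
In the situation of (a), the same argument gives $\rank\X_0^\eta/p=\rank\mathcal S(\eta)$. So (a) follows from Lemma \ref{nonzero} and Proposition \ref{euler}.

For (b), note that $W\mapsto\mathcal S(W)$ is left exact. Indeed, the coefficient modules have no invariants at any finite place, because $\kappa$ has infinite image on each decomposition group. At $\infty$, every exact sequence of modules $W$ splits. The composition factors of $k[G]$ are the characters $\xi$ of order prime to $p$, so $\mathcal S(k[G])=0$. Hence $\X_0$ is finitely generated over $\Z_p$.

In particular $\HH^2$ is torsion, and the Euler characteristic formula shows that $\HH^1$ has rank $d$. It is free: it has no $X$-torsion, and $\HH^1/X$ embeds into the torsion-free group $H^1(G_\Sigma(K),T)$.

Finally, consider the image of $z$ in $H^1(G_\Sigma,E[p]\otimes\Lb[G])$. Every nonzero ideal of $k((X))[G]$ contains one of the elements $\sum_g\xi(g)^{-1}g$. Multiplication by this element factors as
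\[E[p]\otimes\Lb[G]\twoheadrightarrow A\hookrightarrow E[p]\otimes\Lb[G].\]
The second map is injective on $H^1$, as its cokernel has no invariants. By Lemma \ref{nonzero}, the image of $z$ therefore has zero annihilator in $\Lb[G]$. So the map $\Lambda[G]\to\HH^1$ sending $1$ to $z$ is injective modulo $p$. It is a map between free $\Lambda$-modules of rank $d$, and its determinant is not divisible by $p$. This proves the assertions about $Z$.
\end{proof}

\section{Relation to the conjectures of Perrin-Riou and Pollack}\label{relation}

Perrin-Riou's growth formula, as restated in \cite[Section 5]{Sp13}, requires that $a_p=0$ or that her two $\mu$-invariants agree. By Theorem \ref{signed}, the alternating pattern holds for every $E/\Q$ at every odd supersingular prime, and at $p=3$ its $\mu$-terms disappear.

There is also a consequence for the main conjecture. Let $L_p^\sharp,L_p^\flat\in\Lambda$ be the signed $p$-adic $L$-functions of \cite{Po,Sp12}, for trivial $\eta$.

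\begin{corollary}
Let $p=3$ and $*\in\{\sharp,\flat\}$. Then $L_p^*$ is not divisible by $p$, and it lies in the characteristic ideal of the trivial component of $\X^*$.
\end{corollary}

\begin{proof}
The function $L_p^*$ is the image under $\Col^*$ of a class which satisfies Theorem \ref{kato}(b) without the auxiliary factors. So the proof of Theorem \ref{signed} shows that $p\nmid L_p^*$. By \cite[Theorem 1.4]{Sp12}, $p^jL_p^*$ lies in the characteristic ideal for some $j$. Since $\mu_*=0$, we may take $j=0$.
\end{proof}

In \cite{Sp12}, the value $j=0$ was obtained when the $p$-adic representation is surjective.

The full conjecture is that $\mu_\sharp=\mu_\flat=0$ at every supersingular prime, and for $p\ge5$ we fall short of it. The algebraic half of our argument works for all $p$: if the trivial character is $\nu$-good, then the corresponding $\mu$-invariant vanishes, whatever the Galois image. The obstacle is the sum \eqref{teich}, which has $(p-1)/2$ terms. Proposition \ref{periods} follows the numerators $a\equiv-r/s\pmod{p^n}$ for a fixed rational number $r/s$. Following all the terms at once would require every $\zeta r/s$ to be rational, and this happens only when $\Delta=\{\pm1\}$.

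\end{document}
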